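# The random walk on random walks is diffusive in every dimension $d\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** A walker moves on a Poisson field of independent random walks on $\mathbb Z^d$, with a jump law that depends on the number of particles at its site. For every $d\ge3$, every density and every finite-range jump rule, we prove a strong law of large numbers and an annealed invariance principle, and we determine when the covariance is degenerate. Under an ellipticity assumption we also prove the quenched invariance principle. Outside perturbative regimes, the law of large numbers was known for $d\ge5$ and the annealed diffusive limit for $d\ge9$.

## 1. Introduction

### The model

Let $p$ be a finitely supported probability on $\mathbb Z^d$ whose support lies in no affine hyperplane. Simple random walk, lazy or not, is an example. Fix $\rho>0$. At time $0$ place independent Poisson$(\rho)$ numbers of particles on the sites, and call this law $\mu$. The particles perform independent discrete-time $p$-walks. Let $\eta_t(x)$ be the number of particles at $x$ at time $t$.

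For each $k\ge0$ let $\alpha(k,\cdot)$ be a probability on $\mathbb Z^d$, and assume that
$$R=\{z:\alpha(k,z)>0\text{ for some }k\}$$
is finite. Given $\eta$, the walker starts at $0$ and has the *quenched* law
$$P_\eta(X_{t+1}=x+z\mid X_t=x)=\alpha(\eta_t(x),z).$$
The *annealed* law $\mathbb P$ also averages over $\eta$. The environment is conservative, and its correlations can decay as slowly as $t^{-d/2}$.

### Previous results

The model goes back to den Hollander, Kesten and Sidoravicius [8]. Laws of large numbers and annealed invariance principles were proved in perturbative, ballistic regimes in [3, 4, 9]. For nearest-neighbour walks in $d=1$, monotonicity gives non-perturbative results; see [7, 10].

In higher dimensions, the best non-perturbative results I know are those of Bethuelsen and Völlering [2]. For rules that depend only on whether the site is occupied, they prove:

* for $d\ge5$, the strong law, exponential large deviation bounds, and a central limit theorem with an unidentified slowly varying correction;
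* for $d\ge9$, the annealed invariance principle with $\sqrt n$ scaling.

They suggest that $d\ge3$ should be attainable. They name $d\ge4$ for the strong law and $d\ge5$ for the invariance principle as the goals of further work. I know of no earlier non-perturbative quenched invariance principle for this model.

### The result

Let $W^N(s)=N^{-1/2}(X_{Ns}-Nsv)$ for $s\in[0,1]$, with $X$ interpolated linearly. A *test function* is a function on continuous paths that is bounded by $1$ and $1$-Lipschitz in the supremum norm.

**Theorem.** *Let $d\ge3$, and let $p,\rho,\alpha$ be as above.*

1. *There is a deterministic $v\in\mathbb R^d$ such that $X_n/n\to v$ almost surely.*
2. *There are $C,c>0$ and a Brownian motion $B$ with deterministic covariance $\Sigma$ such that*
$$|\mathbb EF(W^N)-\mathbb EF(B)|\le CN^{-c}$$
*for all test functions $F$. Moreover, $\theta\cdot\Sigma\theta=0$ if and only if $z\mapsto\theta\cdot z$ is constant on $R$.*
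3. *Suppose that $R$ lies in no affine hyperplane, and that $\alpha(k,\cdot)\ge\varepsilon_0q$ for all $k$, where $\varepsilon_0\in(0,1)$ and the probability $q$ is not a point mass. Then for almost every $\eta$, the law of $W^N$ under $P_\eta$ converges to that of $B$.*

Parts 1 and 2 need no assumption on ellipticity, drift or density. The dimensions $d\ge3$ are exactly those in which $t^{-d/2}$ is summable. I do not treat $d\le2$ or exponential large deviation bounds.

### The method

Bandyopadhyay and Zeitouni [1] observed that during a long run of steps in which the walker learns nothing, the environment can erase what was learned before. Their environments refresh independently at each site, so such runs give exact regenerations.

Here particles are never erased. We use runs of a fixed length, after which the conditional law of the environment is within $\chi^2$-divergence $1/4$ of a fixed law. This is possible for $d\ge3$ because the walker's knowledge is a sum of martingale increments, which add in squares. A contraction argument then replaces exact regeneration.

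The description of the conditioned environment in Section 2 is a labelled version of one in [2]. The variance argument in Section 5 follows Ibragimov's for mixing sequences. As in [1], part 3 uses the coin tosses of Comets and Zeitouni [6] and the two-walker method of Bolthausen and Sznitman [5].

### Conventions

Constants $C,c$ may depend on the model. Let $P$ be the transition matrix of $p$, acting on row vectors, and let $p_k=\delta_0P^k$. The standard bound $\|p_k\|_\infty\le C(k+1)^{-d/2}$ gives
$$\|p_k\|_2^2\le\|p_k\|_\infty\le C(k+1)^{-3/2}.\tag{1}$$

The divergence $\chi^2(\nu|\nu')=\int(d\nu/d\nu'-1)^2\,d\nu'$ does not increase under Markov kernels, and
$$|\nu(f)-\nu'(f)|^2\le\chi^2(\nu|\nu')\operatorname{Var}_{\nu'}f.\tag{2}$$

Throughout, $N$ is large and time parameters are $O(N)$. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(N^{-k})$ for every $k$. For deterministic $b>0$, we write $U\prec b$ if $\mathbb E|U/b|^k\le C_{k,\varepsilon}N^\varepsilon$ for all $k,\varepsilon>0$. Both notions are uniform in times, starting points and the explorations defined below. We use the following facts freely.

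* If $U\prec b$, then $|U|\le N^\varepsilon b$ w.o.p. for every $\varepsilon>0$. The converse holds if $|U|/b\le N^C$.
* The relation $\prec$ passes to sums, products, conditional expectations and maxima of polynomially many variables.
* If Hilbert-space-valued martingale differences have norms $\prec b_j$, then their sum has norm $\prec(\sum b_j^2)^{1/2}$. This is Burkholder's inequality.

## 2. Exploring the particle system

**Lemma 1.** *There is $c_0>0$ with the following property. For any deterministic sets $\Gamma_k$ with $|\Gamma_k|\le2$, a $p$-walk $Y$ satisfies $Y_k\notin\Gamma_k$ for all $k\ge1$ with probability at least $c_0$. The same holds for the reversed walk.*

*Proof.* The support of $p$ has at least four points. Ordering $\mathbb Z^d$ lexicographically shows that $|A+\operatorname{supp}p|\ge|A|+3$ for finite nonempty $A$. Hence the set $A_j$ of sites reachable at time $j$ while avoiding the sets $\Gamma_k$ has at least $j$ points. Each is reached in this way with probability at least $p_{\min}^j$, where $p_{\min}$ is the least positive value of $p$.

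A walk started uniformly on $A_j$ at time $j$ hits a later set with probability at most $2\sum_{k\ge1}\min(1/j,Ck^{-3/2})$. Fix $j$ so that this is at most $1/2$, and take $c_0=p_{\min}^j/2$. ∎

An *exploration* proceeds as follows. At time $t$ it chooses a set $\Gamma_t$, using earlier observations and independent randomness. It sees which particles are at each site of $\Gamma_t$, and labels those not seen before. We require $\Gamma_t\subset\{X_t,\widetilde X_t\}$, where $X,\widetilde X$ are two walkers with deterministic starting points that are conditionally independent given $\eta$.

Let $\mathcal G_t$ be the information gathered at times before $t$, including the steps of the walkers being followed. Let $n_t$ be the number of particles seen at time $t$, with $n_t=0$ for $t<0$. Let $\mathcal L_t$ be the set of particles labelled before time $t$. The *age* of such a particle is the time since it was last seen.

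For the realized sets $\Gamma_t$, define the killed kernels and the functions $e_{s,t}$ by
$$gK_t=(g1_{\Gamma_t^c})P,\qquad K_{s,t}=K_s\cdots K_{t-1},\qquad e_{s,t}=\mathbf 1K_{s,t}.$$
Given $\mathcal G_t$, the configuration $\eta_t$ is the sum of the following independent parts:

* a Poisson field of unlabelled particles, with intensity $\rho e_{0,t}$;
* one particle for each $i\in\mathcal L_t$. If it was last seen at site $y$ at time $s$, its law $g_{i,t}$ is $\delta_yPK_{s+1,t}$, normalized.

This follows by induction. An observation conditions each labelled particle separately and reveals the Poisson field on $\Gamma_t$. All particles then move independently.

Let $a$ be the age of $i$ at time $t$. By Lemma 1 and (1),
$$c_0\le e_{s,t}\le1,\qquad \|g_{i,t}P^k\|_2^2\le\|g_{i,t}P^k\|_\infty\le C(a+k)^{-3/2}.\tag{3}$$

Call this conditional law $\pi_t$. Let $\pi_{s,t}$ be the law that one would compute if the exploration had begun at time $s$. It consists of a Poisson field of intensity $\rho e_{s,t}$ together with the particles last seen in $[s,t)$, which keep their laws $g_{i,t}$.

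**Lemma 2.** *We have $n_t\prec1$. Also, w.o.p. $\sum_{t\in I}n_t\le C|I|$ for all intervals $I$ of length at least $\log^2N$.*

*Proof.* The variable $n_t$ is at most twice the maximum of $O(N^d)$ Poisson$(\rho)$ variables. This gives the first claim.

For the second, we may assume $I\subset[0,\infty)$. Fix a path $(x_t)_{t\in I}$. The particle trajectories that meet it form a Poisson process of total intensity at most $\rho|I|$. By Lemma 1, each makes at least $j$ further meetings after its first with probability at most $(1-c_0)^j$. Therefore
$$\mathbb E\exp\Big(c\sum_{t\in I}\eta_t(x_t)\Big)\le e^{C|I|}.$$
A walker has at most $CN^d|R|^{|I|}$ possible paths on $I$. Markov's inequality and a union bound finish the proof. ∎

## 3. How much the past matters

**Lemma 3.** *Let $\lambda>0$ and $\lambda'\ge0$ be intensities on $\mathbb Z^d$ that differ at finitely many sites. Let $\nu$ be the law of a Poisson$(\lambda')$ field plus finitely many independent particles with finitely supported laws $g_i$. Put*
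$$\|f\|_\lambda^2=\sum_x \frac{f(x)^2}{\lambda(x)},\qquad w=\lambda'-\lambda+\sum_ig_i,\qquad T=\sum_i\|g_i\|_\lambda^2.$$
*If $T\le1/2$, then $1+\chi^2(\nu|\mathrm{Poi}(\lambda))\le\exp(2\|w\|_\lambda^2+2T)$.*

*Proof.* We use the Segal–Bargmann transform. We may restrict to finitely many sites. The density of $\nu$ grows at most exponentially in the number of particles, so it is square integrable.

In multi-index notation, the Charlier polynomials $C_k$ are defined by
$$\prod_x(1+z_x)^{\eta(x)}e^{-\lambda(x)z_x}=\sum_kC_k(\eta)\frac{z^k}{k!}.$$
They form an orthogonal basis of $L^2(\mathrm{Poi}(\lambda))$, with squared norms $k!\lambda^k$. Integrating against $\nu$ gives
$$\Phi(z):=e^{\langle\lambda'-\lambda,z\rangle}\prod_i(1+\langle g_i,z\rangle)=\sum_k\nu(C_k)\frac{z^k}{k!}.$$

Let $\zeta_x$ be independent rotation-invariant complex Gaussians with $E|\zeta_x|^2=1/\lambda(x)$. The monomials $\zeta^k$ are orthogonal, with squared norms $k!/\lambda^k$. Parseval's identity and the inequality $|1+z|^2\le\exp(2\operatorname{Re}z+|z|^2)$ give
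$$1+\chi^2=\sum_k\frac{\nu(C_k)^2}{k!\lambda^k}=E|\Phi(\zeta)|^2\le E\exp\Big(2\operatorname{Re}\langle w,\zeta\rangle+\sum_i|\langle g_i,\zeta\rangle|^2\Big).$$

Write $\hat f=f/\sqrt\lambda$ and $A=\sum_i\hat g_i\otimes\hat g_i$. The last expectation equals
$$\det(I-A)^{-1}\exp\langle\hat w,(I-A)^{-1}\hat w\rangle.$$
Since $A\ge0$ has trace $T\le1/2$, this is at most $\exp(2T+2\|w\|_\lambda^2)$. ∎

Let $u_s=\mathbb E[\eta_s|\mathcal G_s]-\rho$, a finitely supported function on $\mathbb Z^d$. Write $a_i$ for the ages at time $s$. For $r\ge1$ define
$$h_r(a)=\sum_{k=0}^{r-1}(a+k)^{-3/2},\qquad H_s(r)=\sum_{i\in\mathcal L_s}h_r(a_i),$$
$$Q_s(r)=\|u_sP^r\|_2^2+r^{-1}\|u_s\|_2^2+r^{-3/4}H_s(r).$$
Note that
$$H_s(r)\le\sum_{a\ge1}n_{s-a}h_r(a),\qquad\sum_{a\ge1}h_r(a)\le C\sqrt r.\tag{4}$$
Let $Z_{s,t}$ be the number of particles of $\mathcal L_s$ that are seen again during $[s,t)$.

**Proposition 4.** *There is $c_1>0$ such that, for $t=s+r$,*
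$$\chi^2(\pi_t|\pi_{s,t})\le C\big(Q_s(r)+r^{-3/4}Z_{s,t}\big)$$
*whenever the expression in parentheses is at most $c_1$.*

*Proof.* Let $\mathcal U\subset\mathcal L_s$ be the set of particles not seen again. The particles last seen in $[s,t)$ are a common independent summand of the two laws, so we may drop them. We apply Lemma 3 with $\lambda=\rho e_{s,t}$, $\lambda'=\rho e_{0,t}$ and the laws $g_{i,t}$, $i\in\mathcal U$. By (3), $\|\cdot\|_\lambda\le C\|\cdot\|_2$ and
$$T\le C\sum_i(a_i+r)^{-3/2}\le CH_s(r)/r.$$

Let $1-b_i$ be the mass of $g_{i,s}K_{s,t}$. Then $b_i\le Ch_r(a_i)$ by (3), and $g_{i,s}K_{s,t}=(1-b_i)g_{i,t}$ for $i\in\mathcal U$. Since $u_s=\rho e_{0,s}-\rho+\sum_ig_{i,s}$, the vector $w$ of Lemma 3 is
$$w=u_sK_{s,t}+\sum_{i\in\mathcal U}b_ig_{i,t}-\sum_{i\in\mathcal L_s\setminus\mathcal U}g_{i,s}K_{s,t}.$$
By (3), the two sums have total $\ell^2$ norm at most $Cr^{-3/4}(H_s(r)+Z_{s,t})$.

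For the first term, telescope:
$$u_sK_{s,t}=u_sP^r-\sum_{k=0}^{r-1}\big((u_sP^k)1_{\Gamma_{s+k}}\big)PK_{s+k+1,t}.$$
Since $\|u_sP^k\|_\infty\le\|u_s\|_2\|p_k\|_2$, the sum has $\ell^2$ norm at most
$$C\|u_s\|_2\sum_{k<r}(k+1)^{-3/4}(r-k)^{-3/4}\le Cr^{-1/2}\|u_s\|_2.$$
For $c_1\le1$ we obtain $\|w\|_\lambda^2+T\le C(Q_s(r)+r^{-3/4}Z_{s,t})$. If $c_1$ is small, Lemma 3 gives the claim. ∎

We next bound $Q_s$. Put $\xi_t=\mathbb E[\eta_t|\mathcal G_{t+1}]-\mathbb E[\eta_t|\mathcal G_t]$, with $\xi_t=0$ for $t<0$. These are martingale differences, and $u_{t+1}=(u_t+\xi_t)P$. Hence
$$u_sP^r=\sum_{a\ge1}\xi_{s-a}P^{a+r}.\tag{5}$$
Let $\bar n_t=2\sup_x\mathbb E[\eta_t(x)|\mathcal G_t]$. By (3),
$$\bar n_t\le2\rho+C\sum_{a\ge1}n_{t-a}a^{-3/2}.\tag{6}$$
We claim that
$$\|\xi_t\|_1\le2(n_t+\bar n_t),\qquad \mathbb E\big[\|\xi_tP^k\|_2^2\,\big|\,\mathcal G_t\big]\le C\bar n_t(k+1)^{-3/2}.\tag{7}$$

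To see this, condition also on $\Gamma_t$. Then $\xi_t$ is a sum of independent centred terms. Labelled particle $i$ is seen with probability $\beta_i=g_{i,t}(\Gamma_t)$. Its term has $\ell^1$ norm at most $2$ if it is seen, and $2\beta_i$ otherwise. Each $y\in\Gamma_t$ contributes $\delta_y$ times a centred Poisson variable of variance $\rho e_{0,t}(y)$. The $\beta_i$ and these variances sum to at most $\bar n_t$. Both bounds follow, using $\|fP^k\|_2\le\|f\|_1\|p_k\|_2$.

**Proposition 5.** *For $s<t$, $\ \|\pi_t-\pi_{s,t}\|_{\rm TV}\prec(t-s)^{-1/8}$.*

*Proof.* Lemma 2, (6) and (7) give $\|\xi_j\|_1\prec1$. Burkholder's inequality in (5) then gives $\|u_sP^r\|_2\prec(r+1)^{-1/4}$ for all $r\ge0$.

Take $r=t-s$. By (4), $H_s(r)\prec\sqrt r$, so $Q_s(r)\prec r^{-1/4}$. At time $s+k$, the particles of $\mathcal L_s$ not yet seen again are seen conditionally independently, with probabilities at most $C(a_i+k)^{-3/2}$. Thus $\mathbb E[e^{Z_{s,t}}|\mathcal G_s]\le e^{CH_s(r)}$, and so $Z_{s,t}\prec\sqrt r$.

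By Proposition 4 and (2), the total variation distance is at most $C(Q_s(r)+r^{-3/4}Z_{s,t})^{1/2}$. This bound is trivial when the hypothesis of Proposition 4 fails. ∎

The run length $L$ will be a large constant, independent of $N$. Call a time $s$ *good* if $Q_s(L)\le C_*L^{-1/4}$.

**Lemma 6.** *The constant $C_*$ can be chosen independently of $L$ so that the following holds for all fixed $L\ge1$ and $\varepsilon>0$. W.o.p., at least half of the times in every interval of length at least $N^\varepsilon$ are good.*

*Suppose also that events $E_s\in\mathcal G_{s+L}$ satisfy $\mathbb P(E_s|\mathcal G_s)\ge c_L>0$ whenever $s$ is good. Then w.o.p. every such interval contains a good $s$ for which $E_s$ occurs.*

*Proof.* Fix an interval $I$ of length $m\ge N^\varepsilon$. By Lemma 2, (4) and (6), w.o.p. the average of $H_s(L)$ over $I$ is at most $C\sqrt L$, and the average of $\bar n_s$ over every backward translate of $I$ is at most $C$.

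Let $r\in\{0,L\}$ and $\ell=\lceil\sqrt m\rceil$. Let $U_s$ be the part of the sum (5) with $a\le\ell$. The rest has $\ell^2$ norm $\prec\ell^{-1/4}$. The variable
$$V_s=\|U_s\|_2^2-\sum_{a\le\ell}\mathbb E\big[\|\xi_{s-a}P^{a+r}\|_2^2\,\big|\,\mathcal G_{s-a}\big]$$
is $\mathcal G_s$-measurable, has mean zero given $\mathcal G_{s-\ell}$, and satisfies $V_s\prec1$. Here $\mathcal G_j$ is trivial for $j\le0$.

Apply Burkholder's inequality on each residue class modulo $\ell$. It shows that the average of $V_s$ over $I$ is $\prec(\ell/m)^{1/2}$. By (7), w.o.p. the average of $\|u_sP^r\|_2^2$ is therefore at most
$$C\sum_{a\ge1}(a+r)^{-3/2}+o(1)\le C(r+1)^{-1/2}+o(1).$$
So w.o.p. the average of $Q_s(L)$ is at most $CL^{-1/4}$, with $C$ independent of $L$. Take $C_*=2C$.

For the last assertion, choose good times in $I$ successively, each being the first that is at least $L$ after the previous one. These are stopping times, and w.o.p. there are at least $k=\lfloor m/2L\rfloor$ of them. The probability that the first $k$ exist and all their events fail is at most $(1-c_L)^k$. ∎

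We always take $L$ large enough that $C_*L^{-1/4}\le1$ and, by Proposition 4,
$$s\text{ good and }Z_{s,s+L}=0\quad\Longrightarrow\quad\chi^2(\pi_{s+L}|\pi_{s,s+L})\le\tfrac14.\tag{8}$$

## 4. Approximate regeneration

Let $\mathcal F_t$ be the filtration of the exploration $\Gamma_t=\{X_t\}$. Let $\mathcal J_t$ be that of the joint exploration $\Gamma_t=\{X_t,\widetilde X_t\}$. We first work with $\mathcal F$.

Let $\mathfrak h_{s,t}$ be the record of steps and observations during $[s,t)$, up to relabelling, as if the exploration had begun at $s$. Every possible value of $\mathfrak h_{s,t}$ is a possible value of $\mathfrak h_{0,t-s}$. Seen from the walker, $\pi_{s,t}$ is the same function of $\mathfrak h_{s,t}$ as $\pi_{t-s}$ is of $\mathfrak h_{0,t-s}$.

Fix $z_0$ with $\alpha(0,z_0)>0$. Let $E_s$ be the event that at each time in $[s,s+L)$ the walker's site is empty and its step is $z_0$. Then
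$$Q_s(L)\le1\quad\Longrightarrow\quad\mathbb P(E_s|\mathcal F_s)\ge c_L>0.\tag{9}$$
Indeed, the Poisson part avoids the prescribed path with probability at least $e^{-\rho L}$. Labelled particle $i$ avoids it with a probability $1-b_i\ge c_0$, by Lemma 1. Hence $1-b_i\ge e^{-Cb_i}$, and $\sum_ib_i\le CH_s(L)\le CL^{3/4}$. The steps contribute the factor $\alpha(0,z_0)^L$.

Call $t$ a *renewal time* if $t-L$ is good and $E_{t-L}$ occurs. At such a time $\pi_{t-L,t}$, seen from the walker, is a fixed law $\mu_*$. By (8), $\pi_t$ seen from the walker has divergence at most $1/4$ from $\mu_*$.

**Proposition 7.** *Let $\psi:\mathbb Z^d\to[-1,1]$ be $\lambda$-Lipschitz, with $\lambda\ge c/N$. For $\mathcal H=\mathcal F$ or $\mathcal J$, uniformly in $\psi$,*
$$\mathbb E[\psi(X_{t+n}-X_t)|\mathcal H_t]-\mathbb E\psi(X_n-X_0)\prec\lambda^{1/9}.$$

*Proof.* We may assume $\lambda\le1$. Fix a small $\varepsilon>0$ and set
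$$m=\lceil N^\varepsilon\lambda^{-8/9}\rceil,\qquad b=m^{-1/8}+\lambda m\le CN^\varepsilon\lambda^{1/9}.$$
It suffices to prove the bound $\prec b$.

Put $\Psi_t=\psi(X_{t+n}-X_t)$, so that $|\Psi_{t+1}-\Psi_t|\le C\lambda$. Write
$$\varphi_t=\mathbb E[\Psi_t|\mathcal F_t]=\varphi(\mathfrak h_{0,t}),\qquad f_t=\varphi(\mathfrak h_{t,t+m}).$$
By Proposition 5,
$$\varphi_{t+m}-f_t\prec m^{-1/8}.\tag{10}$$

Under $\mathbb P_*=\mathbb P(\cdot|E_0)$, the environment seen from the walker at time $L$ has law exactly $\mu_*$. Let $a_*$ and $A$ be the mean and standard deviation of $f_L$ under $\mathbb P_*$. At a renewal time $t$, (2) gives
$$|\mathbb E[f_t|\mathcal F_t]-a_*|\le A/2.$$
Also $\varphi_t=\mathbb E[\varphi_{t+m}|\mathcal F_t]+O(\lambda m)$. Together with (10), this gives
$$1_{\{t\text{ is a renewal time}\}}\,(|\varphi_t-a_*|-A/2)_+\prec b.$$

For general $t$, let $\tau$ be the first renewal time in $[t,t+m]$, or $t+m$ if there is none. By Lemma 6 and (9), there is one w.o.p. Since $\varphi_t=\mathbb E[\varphi_\tau|\mathcal F_t]+O(\lambda m)$, we obtain
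$$(|\varphi_t-a_*|-A/2)_+\prec b\qquad\text{for all }t.\tag{11}$$

Now $\mathbb P_*\le c_L^{-1}\mathbb P$. Using (10) at time $L$ and (11) at time $L+m$, we get, for every $\varepsilon'>0$,
$$A=\|f_L-a_*\|_{L^2(\mathbb P_*)}\le A/2+C_{\varepsilon'}N^{\varepsilon'}b.$$
Thus $A\prec b$, and (11) gives $\varphi_t-\varphi_0\prec b$. This is the claim for $\mathcal F$.

For $\mathcal J$, use the exploration $\mathcal G$ that follows both walkers before time $t$ and only $X$ from then on. Its law $\pi_{t,t+m}$ is the same as for $\mathcal F$. Applying Proposition 5 to both explorations gives
$$\mathbb E[\Psi_{t+m}|\mathcal G_{t+m}]-\varphi_{t+m}\prec m^{-1/8}.$$
Condition on $\mathcal G_t=\mathcal J_t$, and use $\varphi_{t+m}-\varphi_0\prec b$ and $|\Psi_{t+m}-\Psi_t|\le C\lambda m$. ∎

## 5. Moments and the law of large numbers

**Proposition 8.** *There are $v$ and $\Sigma$ such that $S_{t,n}=X_{t+n}-X_t-nv$ satisfies, for $\mathcal H=\mathcal F$ or $\mathcal J$,*
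$$S_{t,n}\prec n^{1/2},\qquad\mathbb E[S_{t,n}|\mathcal H_t]\prec n^{4/9},\qquad\mathbb E[S_{t,n}S_{t,n}^{\mathsf T}|\mathcal H_t]-n\Sigma\prec n^{17/18}.$$
*If $\theta\cdot\Sigma\theta=0$, then $\theta\cdot S_{t,n}\prec1$.*

Part 1 of the Theorem follows from the first bound and the Borel–Cantelli lemma.

*Proof.* We use an elementary fact about sequences with $|a_{n+k}-a_n-a_k|\le C(n+k)^\gamma$.

* If $\gamma>1$, then $a_n=O(n^\gamma)$, by repeated halving.
* If $0<\gamma<1$, then $a_n=an+O(n^\gamma)$ for some $a$. Indeed, $\lim_j2^{-j}a_{2^jn}$ exists, is additive in $n$, and is within $O(n^\gamma)$ of $a_n$.

Fix $\theta\in\mathbb R^d$ and $w\in\mathbb R$. Put $Y_{t,n}=\theta\cdot(X_{t+n}-X_t)-nw$. Call $\beta\in(0,1]$ *admissible* if $Y_{t,n}\prec n^\beta$. The value $\beta=1$ is admissible.

*Step 1: consequences of admissibility.* Let $\beta$ be admissible. Clip $Y_{t,n}$ at $\pm N^\varepsilon n^\beta$; w.o.p. this changes nothing. Apply Proposition 7 to the clipped variable and to its square, both normalized to be bounded by $1$. Writing $m_n=\mathbb EY_{0,n}$ and $s_n=\mathbb EY_{0,n}^2$, we get
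$$\mathbb E[Y_{t,n}|\mathcal H_t]-m_n\prec n^{8\beta/9},\qquad\mathbb E[Y_{t,n}^2|\mathcal H_t]-s_n\prec n^{17\beta/9}.\tag{12}$$

Taking $N=n+k$ shows that the elementary fact applies to $(m_n)$ with $\gamma=8\beta/9+\varepsilon$. The case $\beta=1$, $w=0$ shows that $v=\lim\mathbb EX_n/n$ exists.

From now on take $w=\theta\cdot v$. Then $m_n=O(n^{8\beta/9+\varepsilon})$, so
$$\mathbb E[Y_{t,n}|\mathcal H_t]\prec n^{8\beta/9}.\tag{13}$$
Expand $(Y_{0,n}+Y_{n,k})^2$ and use (12) and (13). This gives
$$|s_{n+k}-s_n-s_k|\le C_\varepsilon(n+k)^{17\beta/9+\varepsilon}.\tag{14}$$

*Step 2: if $\mathbb E[Y_{t,n}^2|\mathcal F_t]\prec n^{2\beta'}$, then $\beta'$ is admissible.* This is the John–Nirenberg argument. Let $T=t+n$ and $b=N^\varepsilon n^{\beta'}$. Let $\bar\tau$ be the first $s\in[t,T]$ with $\mathbb E[\,|Y_{s,T-s}|\mid\mathcal F_s]>b$. W.o.p. $\bar\tau=\infty$.

Put $\tau_0=t$. Let $\tau_{j+1}$ be the first $s\in(\tau_j,T]$ with $|Y_{\tau_j,s-\tau_j}|>4b$, or $\infty$ if there is none. Write this increment as $Y_{\tau_j,T-\tau_j}-Y_{\tau_{j+1},T-\tau_{j+1}}$. On $\{\tau_j<\bar\tau\}$ we get
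$$4b\,\mathbb P(\tau_{j+1}<\bar\tau\mid\mathcal F_{\tau_j})\le2b.$$
Thus $\mathbb P(\tau_j<\bar\tau)\le2^{-j}$. So w.o.p. $|Y_{t,n}|\le(4b+C)\lceil\log^2N\rceil$, as required.

*Step 3: iteration.* If $\beta$ is admissible, (14) gives $s_n=O(n^{\max(1,17\beta/9)+\varepsilon})$. By (12) and Step 2, $\max(1/2,17\beta/18)$ is admissible. After finitely many iterations, $1/2$ is admissible.

Now (14) gives $s_n=\sigma_\theta^2n+O(n^{17/18+\varepsilon})$. The three bounds follow from (12), (13) and polarization.

If $\sigma_\theta=0$ and $\beta\le1/2$ is admissible, then (14) gives $s_n=O(n^{17\beta/9+\varepsilon})$. So $17\beta/18$ is admissible. Hence every $\beta\in(0,1]$ is admissible, and $Y_{t,n}\prec1$. ∎

## 6. The annealed invariance principle

**Lemma 9.** *Fix a covariance matrix $\Lambda$. Let $\Delta_1,\dots,\Delta_J$ be random vectors adapted to a filtration $(\mathcal H_j)$, with*
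$$\mathbb E\big|\mathbb E[\Delta_j|\mathcal H_{j-1}]\big|\le\frac1J,\qquad\mathbb E\big|\mathbb E[\Delta_j\Delta_j^{\mathsf T}|\mathcal H_{j-1}]-\Lambda\big|\le\frac1J,\qquad\mathbb E|\Delta_j|^4\le J^{1/100}.$$
*Let $W$ be the polygonal path with $W(j/J)=J^{-1/2}\sum_{i\le j}\Delta_i$. Let $B^\Lambda$ be an independent Brownian motion with covariance $\Lambda$. For every test function $F$, which may be random and $\mathcal H_0$-measurable,*
$$|\mathbb EF(W)-\mathbb EF(B^\Lambda)|\le CJ^{-1/100}.$$

*Proof.* We use Lindeberg's method. Group the increments into $\kappa=\lceil J^{1/20}\rceil$ consecutive groups of nearly equal size. Replace both paths by their linear interpolations between the endpoints of the groups. By the Burkholder and Doob inequalities in $L^4$, the expected error in supremum norm is at most
$$C(J^{1/100}/\kappa)^{1/4}+CJ^{-1/2}.$$
The second term accounts for the conditional means.

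Now $F$ is a function of the $\kappa$ group increments. Convolve it with a Gaussian of standard deviation $\kappa^{-2}$ in each coordinate. This changes it by at most $C/\kappa$, and bounds its partial derivatives of order at most three by $C\kappa^6$.

Replace $\Delta_J,\Delta_{J-1},\dots,\Delta_1$ in turn by independent $N(0,\Lambda)$ vectors. At step $j$, use Taylor's formula and condition on $\mathcal H_{j-1}$ and on the later Gaussians. Each replacement costs at most $C\kappa^6J^{-3/2+1/100}$. All the errors add up to at most $CJ^{-1/100}$. ∎

**Convergence in part 2.** Cut $[0,N]$ into $J=\lfloor N^{1/100}\rfloor$ blocks at the times $\lfloor jN/J\rfloor$. Let $\Delta_j$ be $(J/N)^{1/2}$ times the increment of $X_t-tv$ over block $j$. By Proposition 8, the hypotheses of Lemma 9 hold for large $N$ with $\Lambda=\Sigma$, and $\|W^N-W\|_\infty\prec J^{-1/2}$. This proves the estimate in part 2.

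**Degeneracy in part 2.** If $\theta\cdot z$ is constant on $R$, then $\theta\cdot X_n$ is deterministic, so $\theta\cdot\Sigma\theta=0$.

Suppose for a contradiction that $\theta\cdot\Sigma\theta=0$, that $\alpha(k_j,z_j)>0$ for $j=1,2$, and that $\theta\cdot z_1\ne\theta\cdot z_2$. Let $m=\lfloor\sqrt N\rfloor$ and $M_t=\mathbb E[\theta\cdot S_{0,N}|\mathcal F_t]$.

By Proposition 8, $\theta\cdot S_{t,n}\prec1$. Clip $\theta\cdot S_{\tau+m,N-\tau-m}$ at $\pm N^{1/100}$ and apply Proposition 5. This gives deterministic functions $\Phi_\tau$ such that w.o.p., for all $\tau\le N-m$,
$$|M_{\tau+m}-\theta\cdot S_{0,\tau}-\Phi_\tau(\mathfrak h_{\tau,\tau+m})|\le N^{-1/50}.\tag{15}$$

Let $s\le N-2m$ be good and put $\tau=s+1+L$. For $j=1,2$, consider the following continuation. At time $s$ the walker sees no labelled particle and exactly $k_j$ new ones. It steps by $z_j$, and then $E_{s+1}$ occurs.

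The first step has conditional probability bounded below, by (3) and the argument for (9). Since $s$ is good, $\|u_s\|_2\le CL^{3/8}$. Also $\bar n_s\le2\rho+2\|u_s\|_2$, so (7) gives $\|\xi_s\|_1\le CL^{3/8}$. Finally, $H_{s+1}(L)\le H_s(L)+Ck_j$. These bounds imply
$$Q_{s+1}(L)\le CL^{-1/4},$$
with $C$ independent of $L$.

Take $L$ large. By (9), each continuation has conditional probability at least some $c>0$. By Proposition 4, after either one the environment seen from the walker at time $\tau$ has divergence at most $1/4$ from $\mu_*$. We can therefore couple the two continuations so that their records $\mathfrak h_{\tau,\tau+m}$ agree with probability at least $1/2$.

Their values of $\theta\cdot S_{0,\tau}$ differ by $\theta\cdot(z_1-z_2)\neq0$. By Markov's inequality, w.o.p. the conditional probability that (15) fails is $o(1)$ after either continuation. So w.o.p., at every good $s\le N-2m$,
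$$\operatorname{Var}(M_{s+1+L+m}\mid\mathcal F_s)\ge c.$$

Apply this at the first good time in each interval $[3im,(3i+1)m]\subset[0,N-2m]$. These times exist w.o.p. by Lemma 6. Orthogonality of martingale increments gives $\operatorname{Var}M_N\ge c\sqrt N$. This contradicts $M_N=\theta\cdot S_{0,N}\prec1$, and part 2 is proved. ∎

## 7. The quenched invariance principle

Assume the hypotheses of part 3. By part 2, $\Sigma$ is positive definite. Let $D_t=X_t-\widetilde X_t$, and define $\widetilde S_{t,n}$ and $\widetilde W^N$ from $\widetilde X$.

### Distant walkers are nearly uncorrelated

**Lemma 10.** *There is $c_2>0$ such that, for $\sqrt N\le n\le N$, $A\in\mathcal J_t$ and $\varepsilon>0$,*
$$\frac1n\mathbb E\Big[1_A\big|\mathbb E[S_{t,n}\widetilde S_{t,n}^{\mathsf T}|\mathcal J_t]\big|\Big]\le C_\varepsilon N^{-c_2}+C_\varepsilon N^\varepsilon\,\mathbb P\Big(A,\ \min_{t\le s\le t+n}|D_s|<N^{1/200}\Big).$$

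*Proof.* Let $r=N^{1/200}$ and $\ell=\lceil r^{1/(2d+4)}\rceil$. Bisect $[t,t+n)$ repeatedly until all pieces have lengths in $[\ell,2\ell]$.

When an interval of length $k$ is bisected, the cross terms between its halves have conditional expectation $\prec k^{1/2+4/9}=k^{17/18}$. This follows from Proposition 8 by conditioning at the midpoint. The sum over all bisections is $\prec n\ell^{-1/18}$.

Consider a final piece $[s,s+k)$ with $|D_s|\ge r$, and condition on $\mathcal J_s$. The two increments depend only on the walkers' own randomness and on the particles that start in two balls of radius $C\ell$, centred at $X_s$ and $\widetilde X_s$.

Delete all labelled particles of age greater than $cr$, with $c$ small. By (3), the probability that one of them lies in either ball is at most
$$C\ell^d\sum_{a>cr}n_{s-a}a^{-3/2}\prec\ell^dr^{-1/2}.$$
The law of each remaining labelled particle has support of diameter less than $r/2$, so it charges at most one ball. The Poisson fields in the two balls are independent. After the deletion, the two increments are therefore independent.

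By Proposition 8, their original conditional cross moment is thus $\prec\ell^{8/9}+\ell^{d+2}r^{-1/2}\le C\ell^{8/9}$. These pieces contribute $\prec n\ell^{-1/9}$ in total.

On $\{|D_s|<r\}$, use instead that $|S_{s,k}||\widetilde S_{s,k}|\le N^\varepsilon\ell$ w.o.p. Summing over the pieces proves the lemma. ∎

### The walkers separate

Fix $0<\gamma_0<\min(c_2,1/100)$ and let $\gamma=\gamma_0/1000$. For a large $r_0$ define
$$r_{j+1}=r_j^{1+\gamma},\qquad N_j=\lceil r_j^{2+4\gamma}\rceil,\qquad t_j=\sum_{i<j}N_i.$$
Then $t_j\le N_j$. Say that *stage $j$ succeeds* if $|D_s|\ge r_j^{1-\gamma}$ throughout $[t_j,t_{j+1}]$ and $|D_{t_{j+1}}|\ge r_{j+1}$.

**Lemma 11.** *Uniformly in large $r_0$ and in the starting points,*
$$\mathbb P(|D_{t_j}|\ge r_j,\ \text{stage }j\text{ fails})\le Cr_j^{-\gamma}.$$

*Proof.* Write $r=r_j$ and $N=N_j$. Cut the stage into $J=\lfloor N^{\gamma_0}\rfloor$ nearly equal blocks. By Proposition 8, w.o.p. $D$ oscillates by at most $r^{1-\gamma}/2$ within every block.

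Let $\Delta_i\in\mathbb R^{2d}$ be the centred, normalized block increments of the pair, with one modification. From the first block at whose start $|D|<r^{1-\gamma}$, use independent $N(0,\Sigma\oplus\Sigma)$ vectors instead.

W.o.p. the walkers stay at distance at least $N^{1/200}$ during all unmodified blocks. Proposition 8 and Lemma 10 therefore give the hypotheses of Lemma 9, with $\Lambda=\Sigma\oplus\Sigma$.

Take a Brownian motion with covariance $2\Sigma$, started at distance at least $r$ from $0$. Since $d\ge3$, it enters the ball of radius $3r^{1-\gamma}$ about $0$ with probability at most $Cr^{-\gamma}$. At time $N$ it lies in the ball of radius $3r^{1+\gamma}$ with probability at most $Cr^{-\gamma}$.

Apply Lemma 9 to a cutoff of the union of these two events, equal to $1$ on the corresponding events with $3$ replaced by $2$. On rescaled paths, its Lipschitz constant is at most $Cr^{3\gamma}$. We conclude that on $\{|D_{t_j}|\ge r\}$, outside an event of probability
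$$Cr^{-\gamma}+Cr^{3\gamma}J^{-1/100}\le Cr^{-\gamma},$$
the modified difference path stays outside radius $2r^{1-\gamma}$ and ends outside radius $2r^{1+\gamma}$. In that case no modification took place, and the oscillation bound shows that the stage succeeds. ∎

Fix $r_0$ so large that the bounds in Lemma 11 sum to at most $1/4$.

**Lemma 12.** *If both walkers start at $0$, then*
$$\mathbb P\big(|D_s|<N^{1/200}\text{ for some }s\ge N^{1/4}\big)\le CN^{-c}.$$

*Proof.* We use the coins of [1, 6]. At each time, each walker independently takes a *blind* step with probability $\varepsilon_0$. A blind step has law $q$ and involves no observation. Otherwise the walker observes its site and uses the law $(\alpha(k,\cdot)-\varepsilon_0q)/(1-\varepsilon_0)$. The law of the paths is unchanged. Let $\mathcal G$ be the filtration of this exploration.

Take $L\ge r_0$ satisfying (8). Let $E'_s$ be the event that both walkers are blind throughout $[s,s+L)$ and $|D_{s+L}|\ge r_0$. For distinct $z,z'\in\operatorname{supp}q$, one of the vectors $D_s\pm L(z-z')$ has length at least $L$. Hence $\mathbb P(E'_s|\mathcal G_s)\ge c_L>0$.

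Call $\sigma=s+L$ a *restart* if $s$ is good and $E'_s$ occurs. Then $\pi_{s,\sigma}=\mu$, so $\chi^2(\pi_\sigma|\mu)\le1/4$. By (2), every event $A$ concerning the paths after a restart satisfies
$$\mathbb P(A|\mathcal G_\sigma)\le\mathbb P'(A)+\tfrac12\mathbb P'(A)^{1/2}.\tag{16}$$
Here $\mathbb P'$ is the law of two walkers started from the current positions in a fresh environment.

Let $j_*$ be the first index with $r_{j_*}\ge N^{1/100}$. For large $N$, $t_{j_*}\le N^{1/10}$. An *attempt* consists of waiting for the next restart and then observing stages $0,\dots,j_*-1$, timed from that restart. It succeeds if all these stages succeed.

By Lemma 11 and (16), each attempt succeeds with conditional probability at least $1/2$. The conditional probability that it succeeds but some later stage fails is at most $Cr_{j_*}^{-\gamma/2}$.

Make $\lceil\log^2N\rceil$ attempts. By Lemma 6, w.o.p. each waiting time is at most $N^{1/10}$, so all attempts end before time $N^{1/4}$. W.o.p. one of them succeeds. Outside an event of probability $C(\log N)^2r_{j_*}^{-\gamma/2}$, all its later stages succeed too. From the end of that attempt on, $|D_s|\ge r_{j_*}^{1-\gamma}\ge N^{1/200}$. ∎

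### Proof of part 3

Start both walkers at $0$ and let $t=\lceil N^{1/4}\rceil$. Cut $[t,t+N]$ into $J=\lfloor N^{\gamma_1}\rfloor$ nearly equal blocks. For small enough $\gamma_1>0$, Proposition 8 and Lemmas 10 and 12 give the hypotheses of Lemma 9 for the pair, with $\Lambda=\Sigma\oplus\Sigma$.

Shifting time by $t$ changes the rescaled paths by $O(N^{-1/4})$. Hence, for every test function $F$,
$$\big|\mathbb E[F(W^N)F(\widetilde W^N)]-(\mathbb EF(B))^2\big|\le CN^{-c}.$$
The walkers are independent given $\eta$. Combining the last bound with part 2 gives
$$\mathbb E\Big[\big(E_\eta F(W^N)-\mathbb EF(B)\big)^2\Big]\le CN^{-c}.$$

Choose an integer $a>1/c$, and a countable convergence-determining family of test functions. By the Borel–Cantelli lemma, for almost every $\eta$ the process $W^{k^a}$ converges in $P_\eta$-law to $B$ as $k\to\infty$.

Finally, for $(k-1)^a<N\le k^a$,
$$W^N(s)=(k^a/N)^{1/2}\,W^{k^a}(sN/k^a).$$
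Since $N/k^a\to1$, the convergence holds along the full sequence. ∎
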